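# Existence of three-dimensional standing gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional pure gravity water wave equations have smooth standing wave solutions, periodic in time and doubly periodic in space. For every rectangular tank and almost every depth, every linear sloshing mode continues to exact nonlinear standing waves, for a set of amplitudes of density one at zero. The same holds for hexagonal and triangular patterns, and the formal Stokes expansions are asymptotic to all orders. The proof adapts the descent method that Iooss and Plotnikov used for travelling waves. We use it to construct an elliptic operator that almost commutes with the linearized equations, so no reduction to constant coefficients is needed.

## 1. Introduction

Let $\Gamma\subset\mathbb R^d$ be a lattice and $\mathbb T_\Gamma=\mathbb R^d/\Gamma$. A three-dimensional fluid corresponds to $d=2$. An irrotational perfect fluid in $-h<z<\eta(t,x)$, with unit gravity and no surface tension, obeys

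$$
\eta_t=G(\eta)\psi,\qquad 
\psi_t+\eta+\frac{|\nabla\psi|^2}{2}-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=\text{const},\qquad \int_{\mathbb T_\Gamma}\eta\,dx=0. \tag{1}
$$

Here $\psi$ is the trace of the velocity potential and $G(\eta)$ is the Dirichlet–Neumann operator. A *standing wave* is a time-periodic solution with $\eta$ even and $\psi$ odd in $t$. The whole fluid is then at rest twice in each period.

### Previous results

For two-dimensional fluids, standing gravity waves were constructed by Plotnikov and Toland [PT] in finite depth and by Iooss, Plotnikov and Toland [IPT] in infinite depth. Alazard and Baldi [AB] included surface tension. Quasi-periodic standing waves are due to Berti and Montalto [BM] and to Baldi, Berti, Haus and Montalto [BBHM].

For three-dimensional fluids, the known constructions give *travelling* waves. Steady doubly periodic gravity waves were found by Iooss and Plotnikov [IP1, IP2]. The strongest result is that of Feola, Montalto and Terracina [FMT]. For most depths they construct quasi-periodic travelling waves on generic lattices, from wave vectors of pairwise different lengths. Their proof uses the travelling-wave form, through conservation of momentum, and it does not cover standing waves.

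Three-dimensional standing gravity waves were expanded formally by Verma and Keller in 1962 [VK] and have been studied numerically [BS, RW]. See [Gu] for a recent account. To my knowledge their existence has not been proved.

### The result

Call a real function $e\neq0$ on $\mathbb T_\Gamma$ a **simple mode** if $-\Delta e=\kappa^2e$ with $\kappa>0$ and the following holds. There are a finite group $K$ of isometries of $\mathbb T_\Gamma$ and a character $\chi:K\to\{\pm1\}$ such that

$$\{f:\ -\Delta f=\kappa^2f,\ \ f\circ\iota=\chi(\iota)f\ \text{ for all }\iota\in K\}=\mathbb Re .$$

We normalize $e$ so that $e^2$ has mean $2$.

**Theorem.** *Let $e$ be a simple mode, in any dimension $d\ge1$. For almost every $h>0$ there is a measurable set $\mathcal E\subset(0,1)$ with*
$$\lim_{r\to0}|\mathcal E\cap(0,r)|/r=1$$
*such that, for each $\varepsilon\in\mathcal E$, system (1) has a $C^\infty$ standing wave of period $2\pi/\omega$ whose elevation has root mean square $\varepsilon$. With $\omega_0^2=\kappa\tanh(\kappa h)$,*

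$$\eta=\varepsilon e(x)\cos\omega t+O(\varepsilon^2),\qquad \psi=-\varepsilon\omega_0^{-1}e(x)\sin\omega t+O(\varepsilon^2),\qquad \omega=\omega_0+O(\varepsilon^2)$$

*in every $C^k$ norm, as $\varepsilon\to0$ in $\mathcal E$. The formal power series solution in $\varepsilon$ exists and is an asymptotic expansion of these waves to all orders.*

**Examples with $d=2$** (up to normalization).

1. *Rectangular tanks.* Take $e=\cos\kappa_1x_1\cos\kappa_2x_2$ with arbitrary $\kappa_1,\kappa_2>0$ and periods $2\pi/\kappa_i$. Let $K$ be generated by the reflections $x_i\mapsto-x_i$, with $\chi=1$, and the shifts $x_i\mapsto x_i+\pi/\kappa_i$, with $\chi=-1$. The functions with this symmetry are spanned by $\cos j_1\kappa_1x_1\cos j_2\kappa_2x_2$ with $j_1,j_2$ odd, so $e$ is simple. The waves we construct are even about the planes $x_i\in(\pi/\kappa_i)\mathbb Z$, which can therefore be replaced by rigid walls. Every aspect ratio is allowed, including the square.

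2. *Hexagons and triangles.* Let $k_1+k_2+k_3=0$ with $|k_j|=\kappa$, and let these vectors generate the dual lattice. Then $\sum\cos(k_j\cdot x)$ and $\sum\sin(k_j\cdot x)$ are simple. Indeed, the rotation group of order six permutes the six shortest dual vectors cyclically, so each of its characters occurs once.

Infinite depth and stability are not treated here.

### Method

We take two ideas from [IP1]. First, a reflection symmetry closes the particle paths on the surface, so they can be straightened without small divisors. Here the reflection is time reversal. Second, an algebraic *descent*, which goes back to [PT, IPT], removes the dependence on the coordinate along the paths, one order at a time.

In [IP1] one transverse variable remains, and the descent ends with constant coefficients. Here two remain. The descent ends with a variable-coefficient operator on $\mathbb T_\Gamma$, and we have no description of its individual eigenvalues. The new step is to keep only one consequence of the descent: an elliptic operator that commutes with the linearized equation up to a smoothing error. This upgrades $L^2$ bounds for truncated operators to a tame inverse (Section 7). Those $L^2$ bounds hold for most depths by monotonicity (Section 5).

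We also use Taylor's decoupling [Ta], time averaging for sublinear dispersion as in [BBHM, Mo], and eigenvalue variation as in [BB].

## 2. Setting

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. An element $\iota\in K$ acts on $\mathbb T\times\mathbb T_\Gamma$ by $(t,x)\mapsto(t,\iota x)$ if $\chi(\iota)=1$, and by $(t,x)\mapsto(t+\pi,\iota x)$ otherwise. "Invariant" refers to this action. "Even" and "odd" refer to $t$.

We write $\langle\cdot,\cdot\rangle$ for the $L^2$ product with normalized measure, $\|\cdot\|_s$ for the norm of $H^s(\mathbb T\times\mathbb T_\Gamma)$, and $|\cdot|_s$ for the norm of $\mathcal X^s=L^2(\mathbb T;H^s(\mathbb T_\Gamma))$. Also $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

Let $\mathcal Z$ be the space of $u=(w_1,w_2,\mu,\nu)$, where $\mu,\nu\in\mathbb R$ and $w_1,w_2$ are smooth, real and invariant, with $w_1$ even and $w_2$ odd. Define $\mathcal F(u;\varepsilon,h)\in\mathcal Z$ by

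$$
\begin{aligned}
\mathcal F_1&=\partial_tw_2+\mu w_1+\nu+\frac\varepsilon2|\nabla w_2|^2-\frac{\varepsilon\,(G(\varepsilon w_1)w_2+\varepsilon\nabla w_1\cdot\nabla w_2)^2}{2(1+\varepsilon^2|\nabla w_1|^2)},\\
\mathcal F_2&=-\partial_tw_1+G(\varepsilon w_1)w_2,\qquad
\mathcal F_3=\tfrac12(\langle w_1,w_1\rangle-1),\qquad \mathcal F_4=\langle w_1,1\rangle .
\end{aligned}
$$

A zero of $\mathcal F$ with $\mu>0$ gives the standing wave

$$\eta=\varepsilon w_1(\omega t,x),\qquad \psi=\varepsilon\omega w_2(\omega t,x),\qquad \omega=\mu^{-1/2}.\tag{2}$$

The condition $\int\eta\,dx=0$ holds because $\mathcal F_2=0$ makes this integral constant in time, and $\mathcal F_4=0$. At $\varepsilon=0$ we have the zero

$$u_0(h)=(e\cos t,\,-\mu_0e\sin t,\,\mu_0,\,0),\qquad \mu_0=(\kappa\tanh\kappa h)^{-1}.$$

Put $c=(u-u_0(h),\varepsilon)$. Norms of tuples include the absolute values of their scalar entries.

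**Conventions.** The depth ranges over a fixed compact interval $I\subset(0,\infty)$. Estimates are asserted for smooth $c$ with $\|c\|_\sigma\le\rho$. The numbers $\sigma$ and $1/\rho$ are increased finitely many times, and **never depend on the Sobolev index $s$**. Constants in $\lesssim$ may depend on $s$. They do not depend on $c$, $h$, or the parameters $\gamma,\delta,N$ below.

We use the standard tame estimates for products, smooth functions of functions, flows, and composition with a diffeomorphism near the identity or its inverse [Ha]. We also use the interpolation inequality

$$\|c\|_{\sigma+a}\|U\|_{r+b}\lesssim\|U\|_{r+a+b}+\|c\|_{\sigma+a+b}\|U\|_r\qquad(a,b\ge0),\tag{3}$$

which holds equally with $|U|$ in place of $\|U\|$.

## 3. Symbols and the Dirichlet–Neumann operator

Let $S^r$ be the class of smooth symbols $a=a^\flat(\xi)+a^\sharp(t,x,\xi)$, depending on $(c,h)$, whose *flat part* $a^\flat$ is independent of $c$ and which satisfy

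$$|\partial_\xi^\beta a^\flat|\lesssim\langle\xi\rangle^{r-|\beta|},\qquad \|\partial_\xi^\beta a^\sharp(\cdot,\xi)\|_s\lesssim\langle\xi\rangle^{r-|\beta|}\|c\|_{s+\sigma_\beta}\quad(s\ge0)$$

for every $\beta$. The loss $\sigma_\beta$ may depend on $a$ and $\beta$, but not on $s$. The constants may also depend on $\beta$ and on an upper bound for $\|c\|_{\sigma_\beta}$. Only finitely many symbols and indices $\beta$ enter the final estimates.

Define $\operatorname{Op}(a)e^{ik\cdot x}=a(t,x,k)e^{ik\cdot x}$ for $k$ in the dual lattice $\Gamma^*$, and let $\Psi^r=\operatorname{Op}S^r$. These operators act at each fixed time. We use the same notation for matrices.

**Lemma 1.**

(a) *If $a\in S^r$ and $b\in S^{r'}$, then $ab\in S^{r+r'}$, and $\operatorname{Op}(a)\operatorname{Op}(b)-\operatorname{Op}(ab)$ lies in $\Psi^{r+r'-1}$ with zero flat part. The class $S^r$ is preserved by $\partial_t$, by time averaging, and by $\partial_t^{-1}$ on symbols of zero time average. If $a\in S^0$, $a^\flat=0$ and $f$ is holomorphic near $0$, then $f(a)\in S^0$.*

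(b) *If $A\in\Psi^r$, then*
$$|AU|_s\lesssim|U|_{s+r}+\|c\|_{s+\sigma}|U|_0\qquad(s\ge0).\tag{4}$$
*For $r\ge0$ the same holds in the norms $\|\cdot\|_s$. On any fixed bounded range of real $s$, the operator $A^\sharp:H^{s+r}(\mathbb T_\Gamma)\to H^s(\mathbb T_\Gamma)$ has norm $O(\|c\|_\sigma)$, uniformly in $t$.*

*Proof.* Let $b_k(t,x,\xi)=\hat b(t,k,\xi)e^{ik\cdot x}$ be the Fourier components of $b^\sharp$. The symbol of the difference in (a) is

$$\sum_k\big(a(t,x,\xi+k)-a(t,x,\xi)\big)b_k=\sum_k\int_0^1k\cdot\partial_\xi a(t,x,\xi+\theta k)\,d\theta\ b_k .$$

It and its $\xi$-derivatives are bounded by the tame product estimate, together with

$$\langle\xi+\theta k\rangle^n\lesssim\langle\xi\rangle^n\langle k\rangle^{|n|},\qquad \sum_k\langle k\rangle^{|n|}\|b_k\|_s\lesssim\|b^\sharp\|_{s+|n|+d}.$$

The other statements in (a) follow from the product and chain rules.

For (b), the space-time Fourier coefficients satisfy $|\widehat{a^\sharp}(j,k)|\lesssim\langle k\rangle^r\langle j\rangle^{-n}\|c\|_{n+\sigma}$ for every $n\ge0$. For $s\ge0$, use $\langle k+k'\rangle^s\lesssim\langle k\rangle^s+\langle k'\rangle^s$ and Young's inequality. This gives $|AU|_s\lesssim|U|_{s+r}+\|c\|_{s+\sigma}|U|_r$, and (3) gives (4). The proof for $\|\cdot\|_s$ is the same. For the last assertion use $\langle k+k'\rangle^s\lesssim\langle k\rangle^s\langle k'\rangle^{|s|}$ instead. ∎

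Let $\mathcal S=\mathbb T_\Gamma\times(-1,0)$ and $\mathbb A^\flat=\operatorname{diag}(h,\dots,h,h^{-1})$. For a possibly complex matrix $\mathbb A(t,x,z)$ uniformly close to $\mathbb A^\flat$, define $\mathcal G_{\mathbb A}$ by

$$\int_{\mathbb T_\Gamma}(\mathcal G_{\mathbb A}v)\,\overline{\Theta|_{z=0}}=\int_{\mathcal S}\mathbb A\nabla_{x,z}\Phi\cdot\nabla_{x,z}\overline\Theta\qquad(\Theta\in H^1(\mathcal S)).\tag{5}$$

Here $\Phi$ is the unique function with trace $v$ at $z=0$ for which the right side vanishes whenever $\Theta|_{z=0}=0$. By the Lax–Milgram theorem, $\mathcal G_{\mathbb A}:H^{1/2}\to H^{-1/2}$ depends holomorphically on $\mathbb A\in L^\infty$.

**Lemma 2.** *If $\sup_z\|\mathbb A-\mathbb A^\flat\|_s\lesssim\|c\|_{s+\sigma}$ for all $s\ge0$, then $\mathcal G_{\mathbb A}\in\Psi^1$, with flat part $|\xi|\tanh(h|\xi|)$.*

*Proof.* For $\xi\in\mathbb R^d$ put $\mathsf D=(\nabla_x+i\xi,\partial_z)$. Let $\Phi(\xi)$ equal $1$ at $z=0$ and satisfy $\int_{\mathcal S}\mathbb A\mathsf D\Phi\cdot\overline{\mathsf D\Theta}=0$ for all $\Theta$ vanishing at $z=0$. Write $\Phi=\Phi^\flat+\Phi^\sharp$, where

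$$\Phi^\flat=\frac{\cosh(h|\xi|(1+z))}{\cosh(h|\xi|)},\qquad \langle\xi\rangle\|\partial_\xi^\beta\Phi^\flat\|_{L^2_z}+\|\partial^\beta_\xi\partial_z\Phi^\flat\|_{L^2_z}\lesssim\langle\xi\rangle^{1/2-|\beta|}.$$

Let $[\,\cdot\,]_s$ be the norm of $L^2_zH^s_{t,x}$. If $\Theta|_{z=0}=0$, then Poincaré's inequality and $\langle\xi\rangle\lesssim\langle k\rangle\langle k+\xi\rangle$ give

$$[\Theta]_s\lesssim\langle\xi\rangle^{-1}[\mathsf D\Theta]_{s+1}\qquad(s\in\mathbb R).\tag{6}$$

Suppose that $\phi|_{z=0}=0$ and $\int\mathbb A\mathsf D\phi\cdot\overline{\mathsf D\Theta}=\int (F\cdot\overline{\mathsf D\Theta}+F_0\overline\Theta)$ for all such $\Theta$. Then, for integers $s\ge0$ and uniformly in $\xi$,

$$[\mathsf D\phi]_s\lesssim\Xi_s+\|c\|_{s+\sigma}\Xi_0,\qquad \Xi_s=[F]_s+\langle\xi\rangle^{-1}[F_0]_{s+1}.\tag{7}$$

For $s=0$ this follows from coercivity and (6) with index $-1$. For $s\ge1$, differentiate the equation in $(t,x)$, using difference quotients. The commutator terms are $O([\mathsf D\phi]_{s-1}+\|c\|_{s+\sigma}[\mathsf D\phi]_0)$, and the first of these is absorbed by interpolation.

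The function $\phi=\partial_\xi^\beta\Phi^\sharp$ solves such a problem. Its $F$ consists of $-(\mathbb A-\mathbb A^\flat)\partial_\xi^\beta(\mathsf D\Phi^\flat)$ and of entries of $\mathbb A$ times $\partial_\xi^{\beta'}\Phi^\sharp$. Its $F_0$ consists of entries of $\mathbb A$ times $\mathsf D\partial_\xi^{\beta'}\Phi^\sharp$ or $\partial_\xi^{\beta''}\Phi^\sharp$. Here $|\beta'|=|\beta|-1$ and $|\beta''|=|\beta|-2$. Induction on $|\beta|$, using (6) and (7), gives

$$[\mathsf D\partial_\xi^\beta\Phi^\sharp]_s+\langle\xi\rangle[\partial_\xi^\beta\Phi^\sharp]_s\lesssim\langle\xi\rangle^{1/2-|\beta|}\|c\|_{s+\sigma_\beta}.$$

For $\xi\in\Gamma^*$, take $v=e^{i\xi\cdot x}$ and $\Theta=e^{i\xi\cdot x}\theta(x)\Phi^\flat$ in (5). This shows that $\mathcal G_{\mathbb A}$ has the symbol

$$g=\int_{-1}^0\Big(\mathbb A\mathsf D\Phi\cdot\overline{\mathsf D\Phi^\flat}-\Phi^\flat\,\nabla_x\cdot(\mathbb A\mathsf D\Phi)_{\rm hor}\Big)dz,$$

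where "hor" denotes the first $d$ components. The bounds above give $g\in S^1$, and $g^\flat=h^{-1}\partial_z\Phi^\flat|_{z=0}=|\xi|\tanh(h|\xi|)$. ∎

Let $X$ be a diffeomorphism of $\mathbb T_\Gamma$ near the identity. Write $J=\det\partial_xX$ and $\tilde f=f\circ X$. Let $\mathbb B$ be the Jacobian matrix of $(x,z)\mapsto(X(x),hz+(1+z)\tilde\eta(x))$. Changing variables in the Dirichlet integral gives

$$J\,\widetilde{G(\eta)\varphi}=\mathcal G_{\mathbb A}\tilde\varphi,\qquad \mathbb A=(\det\mathbb B)\,\mathbb B^{-1}\mathbb B^{-T}.\tag{8}$$

Take $X=\mathrm{id}$ for the moment. Lemmas 1 and 2 give $\|\mathcal F\|_s\lesssim1+\|c\|_{s+\sigma}$. This remains true for the holomorphic extension of $\mathcal F$ to complex $c$ and complex $h$ near $I$, since a small change of $h$ can be included in $\mathbb A-\mathbb A^\flat$. Cauchy's inequalities, applied in the directions $\hat c_i/\|\hat c_i\|_\sigma$, give for the derivatives with respect to $(c,h)$

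$$\|d^n\mathcal F[\hat c_1,\dots,\hat c_n]\|_s\lesssim\sum_i\|\hat c_i\|_{s+\sigma}\prod_{j\ne i}\|\hat c_j\|_\sigma+\|c\|_{s+\sigma}\prod_j\|\hat c_j\|_\sigma .\tag{9}$$

## 4. Straightening the particle paths

Let $(\eta,\psi)=\varepsilon(w_1,w_2)$, not necessarily a solution, and put

$$B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad \mathfrak a=\mu+B_t+V\cdot\nabla B .$$

The shape derivative formula [La] is

$$d_\eta(G(\eta)\psi)[\zeta]=-G(\eta)(B\zeta)-\nabla\cdot(V\zeta).$$

Write an increment of $u$ as $\hat u=(\zeta,\varphi+B\zeta,\hat\mu,\hat\nu)$. Substitution shows that $\partial_u\mathcal F\,\hat u=f$ is equivalent to

$$
\begin{aligned}
(\partial_t+V\cdot\nabla)\varphi+\mathfrak a\zeta+\hat\mu w_1+\hat\nu&=f_1+Bf_2,&\qquad\langle w_1,\zeta\rangle&=f_3,\\
-\zeta_t-\nabla\cdot(V\zeta)+G(\eta)\varphi&=f_2,&\langle1,\zeta\rangle&=f_4 .
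\end{aligned}\tag{10}
$$

Let $X$ solve $X_t=V(t,X)$ with $X(\pi/2,x)=x$. Since $V$ is odd, $X(t,x)$ and $X(-t,x)$ solve the same equation and agree at $t=0$. So $X$ is even. In particular $X(-\pi,x)=X(\pi,x)$, and hence **$X$ is $2\pi$-periodic in time**.

It follows that $X(3\pi/2,x)=x$ as well. By uniqueness for the differential equation, the map $(t,x)\mapsto(t,X(t,x))$ commutes with the action of $K$. Also $\|X-x\|_s\lesssim\|c\|_{s+\sigma}$.

With this $X$, let $\mathcal G$ be the operator in (8). It is real and symmetric, and Lemma 2 applies to it. Put

$$v=\tilde\varphi,\qquad p=\mu_0J\tilde\zeta,\qquad m=\mu_0J/\tilde{\mathfrak a}.$$

Let $n_1,n_2$ be the Gram–Schmidt orthonormalization of $\tilde w_1,1$ for the product $\langle m\,\cdot,\cdot\rangle$. Write $\hat\mu\tilde w_1+\hat\nu=\alpha_1n_1+\alpha_2n_2$. Then (10) becomes

$$v_t+p/m+\sum_i\alpha_in_i=f_1',\qquad -p_t+\mu_0\mathcal Gv=f_2',\qquad\langle n_i,p\rangle=f'_{i+2}.$$

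Here $f_1'=(f_1+Bf_2)\circ X$ and $f_2'=\mu_0J\tilde f_2$, while $f_3',f_4'$ are linear combinations of $f_3,f_4$ with bounded coefficients.

Set $b_i=\partial_t(mn_i)$ and $\alpha_i^0=\langle mn_i,f_1'\rangle-f'_{i+2}$. The first equation determines $p$. The constraints then give $\alpha_i=\langle b_i,v\rangle+\alpha_i^0$. What remains is

$$Lv:=\partial_t(m\,\partial_tv)+\mu_0\mathcal Gv+\sum_{i=1}^2b_i\langle b_i,v\rangle=f_2'+\partial_t(mf_1')-\sum_i\alpha_i^0b_i.\tag{11}$$

The operator $L$ is symmetric and acts on odd invariant functions. Its coefficients satisfy

$$\|m-1\|_s+\|b_1+e\sin t\|_s+\|b_2\|_s\lesssim\|c\|_{s+\sigma}.$$

All these substitutions are tame and reversible. So it suffices to invert $L$.

## 5. Good depths

Let $\mathcal H$ be the space of odd invariant functions with $\|v\|_{\mathcal H}^2=|v_t|_0^2+|v|_{1/2}^2<\infty$. Then $L:\mathcal H\to\mathcal H^*$ is bounded.

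The odd invariant $L^2$ functions have an orthonormal basis of functions $f(x)\sin lt$, with $l\ge1$ and $-\Delta f=\lambda^2f$, $\lambda\ge0$. Let $\Pi_N$ be the projection onto $\lambda\le N$. At $c=0$ the operator $L=L^\flat$ is diagonal, with entries

$$\Lambda=\lambda q_\lambda(h)-l^2,\qquad q_\lambda(h)=\frac{\tanh h\lambda}{\kappa\tanh h\kappa},$$

except that $\Lambda=1$ on $e\sin t$. Since $e$ is simple, this is the only basis vector with $(l,\lambda)=(1,\kappa)$. Hence $|\Lambda|$ is comparable to $l^2$ whenever $\lambda\le\kappa$.

Define a positive diagonal operator $W$ by

$$W^2=\lambda+l^2q_\lambda\quad(\lambda>\kappa),\qquad W^2=|\Lambda|\exp(h\operatorname{sgn}\Lambda)\quad(\lambda\le\kappa).$$

Then $\|Wv\|_0$ is comparable to $\|v\|_{\mathcal H}$, and $W^{-1}\partial_hW$ is bounded. The operator $M(c,h)=W^{-1}LW^{-1}$ is bounded and self-adjoint. Let $M_N$ be its compression to the range of $\Pi_N$.

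For $0<\gamma\le1$, call $(c,h)$ **$\gamma$-good** if

$$\operatorname{dist}(0,\operatorname{spec}M_N)\ge\gamma N^{-d-2}\qquad\text{for }N=1,2,4,8,\dots$$

For a function of $h\in H\subset I$, let $\|\cdot\|_s^{\rm Lip}$ be the sum of its supremum and its Lipschitz constant in the norm $\|\cdot\|_s$.

**Lemma 3.** *Let $H\subset I$ be closed and let $c=c(h)$ satisfy $\|c\|^{\rm Lip}_\sigma\le\rho$ on $H$. The set of $h\in H$ for which $(c(h),h)$ is $\gamma$-good is closed, and its complement in $H$ has measure $O(\gamma)$.*

*Proof.* We first show that $\partial_hM(0,h)\le-2\delta_0$ for some $\delta_0>0$. For $\lambda\le\kappa$ the entries of $M(0,h)$ are $\pm\exp(\mp h)$, so this is clear. For $\lambda>\kappa$,

$$\partial_h\frac{\lambda q_\lambda-l^2}{\lambda+l^2q_\lambda}=q_\lambda'\,\frac{\lambda^2+l^4}{(\lambda+l^2q_\lambda)^2},\qquad \frac{q_\lambda'}{q_\lambda}=\frac{2\lambda}{\sinh2h\lambda}-\frac{2\kappa}{\sinh2h\kappa}.$$

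Here $1/\kappa\le q_\lambda\le\mu_0$. The last expression is bounded above by a negative constant, because $r/\sinh r$ is strictly decreasing and the set of values $\lambda$ is discrete.

For $\sigma$ large, $(c,h)\mapsto L\in\mathcal L(\mathcal H,\mathcal H^*)$ is $C^2$ with bounded derivatives on $\{\|c\|_\sigma\le\rho\}\times I$. Indeed, $B,V,\mathfrak a$ are holomorphic in $(c,h)$, flows and compositions are $C^2$ after a fixed loss of derivatives, and $\mathcal G_{\mathbb A}$ is holomorphic in $\mathbb A\in L^\infty$.

Therefore $M(c(h),h)-M(0,h)$ has norm and Lipschitz constant $O(\rho)$. For small $\rho$,

$$M(c(h'),h')-M(c(h),h)\le-\delta_0(h'-h)\qquad(h<h'\text{ in }H).\tag{12}$$

After decreasing $\delta_0$, the quadratic form of $M_N$ is at most $-\delta_0\|\cdot\|_0^2$ on the subspace $l>CN$, for a large constant $C$. This subspace has codimension $O(N^{d+1})$ in the range of $\Pi_N$. So the spectrum of $M_N$ above $-\delta_0$ is contained in its top $O(N^{d+1})$ min–max values.

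By (12), each of these values decreases in $h$ at rate at least $\delta_0$. We may assume $\gamma<\delta_0$. The condition at scale $N$ then fails on a set of measure $O(N^{d+1}\cdot\gamma N^{-d-2})$. Summing over dyadic $N$ gives the bound. Closedness follows from the norm continuity of $M_N$. ∎

## 6. Descent

In this section and the next, functions may be complex valued. Fix

$$P=4(d+2).$$

Let $\Omega(\xi)$ be smooth, positive and radial, and equal to $(\mu_0|\xi|)^{1/2}$ for $|\xi|\ge1$. We also write $\Omega$ for the corresponding Fourier multiplier. In terms of $U=(\Omega v,mv_t)$, the equation $Lv=f$ reads $\mathscr LU=(0,f)$, where

$$\mathscr L=\partial_t-\mathcal A+\mathcal R,\qquad \mathcal A=\begin{pmatrix}0&\Omega\, m^{-1}\\-\Omega-\mu_0\mathcal G^\sharp\Omega^{-1}&0\end{pmatrix}\in\Psi^{1/2},$$

$$\mathcal RU=\Big(0,\ (\mu_0\mathcal G^\flat-\Omega^2)\Omega^{-1}U_1+\sum_ib_i\langle b_i,\Omega^{-1}U_1\rangle\Big).$$

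Call $U$ *symmetric* if it is invariant, $U_1$ is odd and $U_2$ is even. Equivalently, $U$ is fixed by the finite group generated by $K$ and the reversal $U(t)\mapsto\operatorname{diag}(-1,1)U(-t)$. The operator $\partial_t-\mathcal A$ commutes with $K$ and anticommutes with the reversal.

**Proposition 4.** *There is a matrix operator $Q\in\Psi^{1/2}$ with flat part $\Omega\,\mathrm{Id}$, commuting with this group, such that $[\partial_t-\mathcal A,Q]\in\Psi^{-P}$.*

*Proof.* **Decoupling.** Let $g$ be the symbol of $\mathcal G$, and put

$$\alpha=\Omega/m,\qquad\beta=\Omega+\mu_0g^\sharp/\Omega,\qquad\varpi=\sqrt{\alpha\beta},\qquad r=\varpi/\alpha.$$

Since $\alpha/\Omega$ and $\beta/\Omega$ are close to $1$, we have $\varpi^{\pm1}\in S^{\pm1/2}$ and $r^{\pm1}\in S^0$. The matrix $\begin{pmatrix}0&\alpha\\-\beta&0\end{pmatrix}$ has eigenvectors $(1,\pm ir)$ with eigenvalues $\pm i\varpi$. Thus

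$$Y=\operatorname{Op}\begin{pmatrix}1&1\\ir&-ir\end{pmatrix},\qquad\mathcal D=\operatorname{Op}\operatorname{diag}(i\varpi,-i\varpi)$$

satisfy, with $n=0$,

$$(\partial_t-\mathcal A)Y-Y(\partial_t-\mathcal D)=E\in\Psi^n,\qquad E^\flat=0.\tag{13}$$

By Lemma 1 and a finite Neumann series, $Y$ has a two-sided inverse modulo operators of any prescribed negative order. This remains true when $Y$ is changed by an element of $\Psi^{-1/2}$.

Suppose (13) holds for some $n\le0$. Write $E=-Y\mathcal N$ modulo $\Psi^{n-1/2}$, with $\mathcal N\in\Psi^n$ of zero flat part. Add the diagonal part of $\mathcal N$ to $\mathcal D$. Replace $Y$ by $Y(1+Z)$, where $Z\in\Psi^{n-1/2}$ is off-diagonal with symbols

$$Z_{12}=-\mathcal N_{12}/(2i\varpi),\qquad Z_{21}=\mathcal N_{21}/(2i\varpi).$$

Modulo $\Psi^{n-1/2}$, the new error is $Y(Z_t-[\mathcal D,Z]-\mathcal N_{\rm off})$. This belongs to $\Psi^{n-1/2}$ by the choice of $Z$. After finitely many steps, (13) holds with $n=-P-1$. The flat parts of $Y$ and of $\mathcal D=\operatorname{diag}(\mathcal D_+,\mathcal D_-)$ have not changed.

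**Removing the time dependence.** Consider the Lie algebra of scalar operators

$$\mathfrak g=\mathbb C\partial_t\oplus\big(\Psi^{1/2}/\Psi^{-P-1}\big).$$

For $S\in\Psi^{1/2}$, the derivation $\operatorname{ad}S$ lowers orders by at least $1/2$. It is therefore nilpotent on $\mathfrak g$, and the finite sum $\exp(\operatorname{ad}S)$ is an automorphism.

Take an element $\partial_t-H-\mathcal N$, where $H\in\Psi^{1/2}$ is independent of $t$ and $\mathcal N\in\Psi^n$ has zero flat part, $n\le1/2$. Move the time average of $\mathcal N$ into $H$, and put $S=-\partial_t^{-1}\mathcal N$. Then $[S,\partial_t]=\mathcal N$, so

$$\exp(\operatorname{ad}S)(\partial_t-H-\mathcal N)=\partial_t-H-\mathcal N',\qquad\mathcal N'\in\Psi^{n-1/2},\quad(\mathcal N')^\flat=0.$$

Start from $\partial_t-\mathcal D_\pm$ and repeat finitely many times. We obtain automorphisms $\Theta_\pm$ with $\Theta_\pm(\partial_t-\mathcal D_\pm)=\partial_t-H_\pm$ in $\mathfrak g$. Here $H_\pm$ is independent of $t$ and has flat part $\pm i\Omega$.

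Since $H_\pm$ commutes with $\partial_t-H_\pm$, the operator $Q_\pm=\mp i\,\Theta_\pm^{-1}H_\pm$ commutes with $\partial_t-\mathcal D_\pm$ modulo $\Psi^{-P-1}$. It is the sum of $\mp iH_\pm$ and finitely many commutators, so its flat part is $\Omega$.

**Conclusion.** Let $Y^-$ invert $Y$ modulo $\Psi^{-P-2}$, with flat part $(Y^\flat)^{-1}$. By (13),

$$(\partial_t-\mathcal D)Y^--Y^-(\partial_t-\mathcal A)\in\Psi^{-P-1}.$$

Hence $Y\operatorname{diag}(Q_+,Q_-)Y^-$ has the required commutator and flat part. So does each of its conjugates under the finite symmetry group. Let $Q$ be their average. ∎

The operator $\mathcal R$ consists of a rapidly decreasing multiplier and a finite-rank term built from the smooth functions $b_i$. Thus $|\mathcal RU|_s\lesssim(1+\|c\|_{s+\sigma})|U|_{-5P}$ for $s\ge0$. It follows that $R=[\mathscr L,Q]$ is bounded from $\mathcal X^s$ to $\mathcal X^{s+P}$ for $|s|\le4P$, and that

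$$|RU|_{s+P}\lesssim|U|_s+\|c\|_{s+\sigma}|U|_0\qquad(s\ge0).\tag{14}$$

For small $\rho$, Lemma 1(b) also shows that $Q:\mathcal X^{s+1/2}\to\mathcal X^s$ is invertible for $|s|\le4P$.

## 7. A tame inverse

**Proposition 5.** *There are exponents $p_s$, nondecreasing in $s$, with the following property. If $(c,h)$ is $\gamma$-good, then $\partial_u\mathcal F$ is a bijection of $\mathcal Z$, and*

$$\|(\partial_u\mathcal F)^{-1}f\|_s\lesssim\gamma^{-p_s}\big(\|f\|_{s+\sigma}+\|c\|_{s+\sigma}\|f\|_\sigma\big)\qquad(s\ge0).\tag{15}$$

*Proof.* By Section 4, it suffices to prove this for $L$ on smooth odd invariant functions. Throughout the proof $U$ is symmetric and $F=\mathscr LU$.

**Step 1: a conditional estimate.** Suppose $U\in\mathcal X^P$ and $F\in\mathcal X^0$. Put $v=\Omega^{-1}U_1$. Then

$$v_t=U_2/m+\Omega^{-1}F_1,\qquad Lv=F_2+\partial_t(m\Omega^{-1}F_1).$$

Consequently

$$\|Lv\|_{\mathcal H^*}\lesssim|F|_0,\qquad\|(1-\Pi_N)v\|_{\mathcal H}\lesssim N^{-P}|U|_P+|F|_0,\qquad|U|_0\lesssim\|v\|_{\mathcal H}+|F|_0.$$

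For dyadic $N$, goodness gives

$$\|\Pi_Nv\|_{\mathcal H}\lesssim\gamma^{-1}N^{d+2}\big(\|Lv\|_{\mathcal H^*}+\|(1-\Pi_N)v\|_{\mathcal H}\big).$$

Given $0<\delta\le1$, choose $N$ comparable to $\delta^{-2/P}$. We obtain

$$|U|_0\lesssim\gamma^{-1}\delta^{-1/2}\big(|\mathscr LU|_0+\delta^2|U|_P\big).\tag{16}$$

**Step 2: removing the high norm.** We claim that

$$U\in\mathcal X^0,\ F\in\mathcal X^P\quad\Longrightarrow\quad U\in\mathcal X^{1/2},\quad|U|_{1/2}\lesssim\gamma^{-3}|F|_P.\tag{17}$$

Let $T=Q^{2P}\in\Psi^P$. The commutator $[\mathscr L,T]=\sum_jQ^jRQ^{2P-1-j}$ is bounded on $\mathcal X^0$.

The operator $T-\Omega^{2P}$ has order $P$ and norm $O(\rho)$. A Neumann series around $1+\delta\Omega^{2P}$ therefore defines $E_\delta=(1+\delta T)^{-1}$, and

$$|E_\delta U|_0+\delta|E_\delta U|_P\lesssim|U|_0,\qquad|E_\delta F-F|_0\lesssim\delta|F|_P.$$

In particular $E_\delta\to1$ strongly on $\mathcal X^0$. The operator $E_\delta$ preserves symmetry, and

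$$\mathscr LE_\delta U=E_\delta F-\delta E_\delta[\mathscr L,T]E_\delta U .$$

This identity is legitimate because $\partial_tU\in\mathcal X^{-1/2}$ and $E_\delta(t):H^s\to H^{s+P}$ is $C^1$ in $t$ for $|s|\le1$. Its last term is $O(\delta|U|_0)$ in $\mathcal X^0$.

Put $U_\delta=(E_{\delta/2}-E_\delta)U$ and $A=|F|_P+|U|_0$. Then

$$|\mathscr LU_\delta|_0\lesssim\delta A,\qquad|U_\delta|_P\lesssim\delta^{-1}A.$$

Applying (16) to $U_\delta$ and to $E_\delta U$ gives

$$|U_\delta|_0\lesssim\gamma^{-1}\delta^{1/2}A,\qquad|E_\delta U|_0\lesssim\gamma^{-1}\big(\delta^{-1/2}|F|_0+\delta^{1/2}|U|_0\big).$$

Since $U=E_\delta U+\sum_{j\ge0}U_{2^{-j}\delta}$, we get

$$|U|_0\lesssim\gamma^{-1}\delta^{-1/2}|F|_P+\gamma^{-1}\delta^{1/2}|U|_0.$$

Taking $\delta$ to be a small multiple of $\gamma^2$ yields $|U|_0\lesssim\gamma^{-2}|F|_P$.

Interpolating the two bounds on $U_\delta$ gives $|U_\delta|_{1/2}\lesssim\gamma^{-1}\delta^{1/4}A$ for every $\delta\le1$. Summing the series from $\delta=1$ proves (17).

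**Step 3: spatial regularity.** We show by induction on $s=0,\frac12,1,\dots$ that $U\in\mathcal X^0$ and $F\in\mathcal X^{s+P}$ imply $U\in\mathcal X^{s+1/2}$ and

$$|U|_{s+1/2}\lesssim\gamma^{-p_s}\mathcal B_s(F),\qquad\mathcal B_s(F)=|F|_{s+P}+\|c\|_{s+\sigma}|F|_P.\tag{18}$$

The symbol of $Q$ is $\Omega(\mathrm{Id}+O(\rho))$. Its inverse defines $Q^-\in\Psi^{-1/2}$ with $Q^-Q-1\in\Psi^{-1}$. Fix $\sigma$ exceeding by $P+1$ the losses in (14), and in (4) for $Q$, $Q^-$ and $Q^-Q-1$. It does not change during the induction.

The case $s=0$ is (17), with $p_0=3$. Assume the statement for $s$, and let $F\in\mathcal X^{s+P+1/2}$. Then $QU\in\mathcal X^0$ is symmetric, and $\mathscr LQU=QF+RU$. By (3), (4), (14), (17) and (18),

$$\mathcal B_s(QF+RU)\lesssim\gamma^{-p_s}\mathcal B_{s+1/2}(F).$$

The induction hypothesis applied to $QU$ gives $|QU|_{s+1/2}\lesssim\gamma^{-2p_s}\mathcal B_{s+1/2}(F)$. Finally, $U=Q^-QU+(1-Q^-Q)U$ gives

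$$|U|_{s+1}\lesssim|QU|_{s+1/2}+|U|_s+\|c\|_{s+\sigma}|U|_{1/2}.$$

This proves (18) for $s+1/2$, with $p_{s+1/2}=2p_s$.

**Step 4: time regularity.** If $F$ is smooth, then Step 3 and the equation $\partial_tU=(\mathcal A-\mathcal R)U+F$ show that $U$ is smooth. For $s\ge1$,

$$\|U\|_s\lesssim|U|_s+\|\partial_tU\|_{s-1}\lesssim|U|_s+\|F\|_{s-1}+\|U\|_{s-1/2}+\|c\|_{s+\sigma}|U|_0.$$

Interpolation absorbs $\|U\|_{s-1/2}$. So every solution $v\in\mathcal H$ of $Lv=f$ with $f$ smooth is itself smooth, is unique, and satisfies the bound in (15).

**Step 5: existence.** Let $\mathcal V=\{v\in\mathcal H:Lv\in\mathcal X^P\}$. By (17), $L\mathcal V$ is closed in the odd invariant part of $\mathcal X^P$. Let $v\in\mathcal X^{-P}$ be odd and invariant, and suppose that it annihilates $L\mathcal V$. We must show that $v=0$.

Since $L$ is symmetric, $Lv=0$ in the sense of distributions. Hence $\partial_t(mv_t)\in\mathcal X^{-P-1}$. The time average of $mv_t$ equals that of $-m_tv$, so $mv_t\in\mathcal X^{-P-1}$. Thus $U=(\Omega v,mv_t)$ belongs to $\mathcal X^{-P-1}$ and satisfies $\mathscr LU=0$.

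Suppose $U\in\mathcal X^{-n/2}$ for an integer $1\le n\le2P+2$. Then $U'=Q^{-n}U\in\mathcal X^0$, and

$$\mathscr LU'=-\sum_{j=0}^{n-1}Q^{j-n}RQ^{n-1-j}U'\in\mathcal X^P.$$

By (17), $U'\in\mathcal X^{1/2}$, so $U\in\mathcal X^{-(n-1)/2}$. Repeating this gives $U\in\mathcal X^0$, and then (17) gives $U=0$.

Hence $L$ is onto. Since $L$ is real, real data have real solutions. ∎

## 8. The nonlinear iteration

**Proposition 6.** *For each sufficiently large integer $j$ there are $\varepsilon_j,\theta_j>0$ with the following property. If $0<\varepsilon<\varepsilon_j$, then for all $h\in I$ outside a set of measure $O(\varepsilon^{\theta_j})$ there is $u\in\mathcal Z$ with*

$$\mathcal F(u;\varepsilon,h)=0,\qquad\|u-u_0(h)\|_j\le\varepsilon^{1/2}.\tag{19}$$

*Proof.* Fix $\varepsilon$ and write $\mathcal F(y)=\mathcal F(u_0(h)+y;\varepsilon,h)$. In this proof all norms are Lipschitz norms in $h$, on the current parameter set.

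Recall that $\mathcal F(u_0(h);0,h)=0$ for all $h$. For $\varepsilon$ and $\|y\|_{2\sigma}$ small, (9) and the mean value theorem give

$$\|\mathcal F(y)\|_s\lesssim\varepsilon+\|y\|_{s+\sigma},\qquad\|\mathcal F'(y)\hat y\|_\sigma\lesssim\|\hat y\|_{2\sigma}.$$

If $\|\hat y\|_{2\sigma}$ is also small, they give

$$\|\mathcal F(y+\hat y)-\mathcal F(y)-\mathcal F'(y)\hat y\|_\sigma\lesssim\|\hat y\|_{2\sigma}^2.$$

On a set of $\gamma$-good parameters, (15) also holds in Lipschitz norms, with larger $\sigma$ and $p_s$. To see this, write $A(h)=\mathcal F'(y(h))$ and apply (9) and (15) to

$$A(h)^{-1}-A(h')^{-1}=A(h)^{-1}\big(A(h')-A(h)\big)A(h')^{-1}.$$

The number $\sigma$ is now fixed.

Let $S_N$ be the Fourier truncation to $\langle(l,k)\rangle\le N$, acting as the identity on scalars. It preserves $\mathcal Z$. Put

$$N_n=N_0^{(3/2)^n},\qquad\gamma_n=2^{-n}\varepsilon^\theta,\qquad y_0=0,\qquad H_0=I.$$

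Let $H_{n+1}$ be the set of $h\in H_n$ for which $((y_n(h),\varepsilon),h)$ is $\gamma_n$-good. On $H_{n+1}$ define

$$v_n=\mathcal F'(y_n)^{-1}\mathcal F(y_n),\qquad y_{n+1}=y_n-S_{N_n}v_n.$$

Write $r_n=\|\mathcal F(y_n)\|_\sigma$ and $A_n(s)=1+\|y_n\|_{s+2\sigma}$. As long as the iterates are small in $\|\cdot\|_{2\sigma}$, we have

$$\|v_n\|_0\lesssim\gamma_n^{-p_0}r_n,\qquad\|v_n\|_s\lesssim\gamma_n^{-p_s}A_n(s).$$

Moreover $\mathcal F(y_{n+1})$ equals $\mathcal F'(y_n)(1-S_{N_n})v_n$ plus the quadratic remainder. So for $s\ge2\sigma$, with $K_n(s)=C_s\gamma_n^{-2p_s}$,

$$
\begin{aligned}
\|y_{n+1}-y_n\|_j&\le K_n(s)N_n^jr_n,\\
A_{n+1}(s)&\le K_n(s)N_n^{2\sigma}A_n(s),\\
r_{n+1}&\le K_n(s)N_n^{4\sigma}\big(r_n^2+N_n^{-s}A_n(s)\big).
\end{aligned}\tag{20}
$$

We have $r_0\le C_0\varepsilon$. Given $j\ge2\sigma$, choose

$$b=4\sigma+1,\quad a=4(j+1),\quad s=3b+2a,\quad\theta=\frac1{4ap_s},\quad N_0=(C_0\varepsilon)^{-1/a}.$$

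Then $a\ge2b+2$. For small $\varepsilon$ we have $K_n(s)=C_s\varepsilon^{-1/(2a)}4^{p_sn}\le N_n$ for all $n$. We claim that

$$r_n\le N_n^{-a},\qquad A_n(s)\le N_n^{2b}.$$

Both bounds hold for $n=0$. Suppose they hold up to $n$. The first line of (20) gives $\|y_{i+1}-y_i\|_j\le N_i^{-3a/4}$ for $i\le n$. Hence $\|y_{n+1}\|_j\lesssim\varepsilon^{3/4}$, which maintains the smallness assumptions. The other two lines give

$$A_{n+1}(s)\le N_n^{3b}=N_{n+1}^{2b},\qquad r_{n+1}\le N_n^{b-2a}+N_n^{-2a}\le N_{n+1}^{-a}.$$

This proves the claim.

On $\bigcap_nH_n$ the iterates converge in $H^j$ to a solution satisfying the bound in (19). By Lemma 3, the complement of this set in $I$ has measure $O(\sum_n\gamma_n)=O(\varepsilon^\theta)$.

It remains to prove smoothness. Fix $\varepsilon$ and any $s'\ge2\sigma$. For all large $n$ we have $K_n(s')\le N_n$, so the second line of (20) gives $A_n(s')=O(N_n^{2b})$. The increments $y_{n+1}-y_n$ are therefore $O(N_n^{3b})$ in $H^{s'}$ and $O(N_n^{-3a/4})$ in $H^0$. By interpolation they are summable in $H^{s'/4}$. Since $s'$ is arbitrary, the limit is smooth. ∎

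## 9. Proof of the Theorem

**The set of amplitudes.** Let $\mathcal C_j$ be the set of $(\varepsilon,h)\in(0,\varepsilon_j)\times I$ for which (19) has a solution in $\mathcal Z$. It is the projection of a Borel subset of a Polish space, so it is Lebesgue measurable. Put

$$\beta_j(r,h)=r^{-1}\big|\{\varepsilon\in(0,r):(\varepsilon,h)\notin\mathcal C_j\}\big|.$$

Proposition 6 and Fubini's theorem give $\int_I\beta_j(r,h)\,dh=O(r^{\theta_j})$. Hence $\sum_n\beta_j(2^{-n},h)<\infty$ for almost every $h$. Also $\beta_j(r,h)\le2\beta_j(2^{-n},h)$ when $2^{-n-1}<r\le2^{-n}$. So for almost every $h$, and for every large $j$, we have $\beta_j(r,h)\to0$ as $r\to0$.

Fix such an $h$. Choose $r_j$ decreasing strictly to $0$ so that $\beta_j(r,h)\le2^{-j}$ for $r\le r_j$. Define

$$\mathcal E=\bigcup_j\{\varepsilon\in[r_{j+1},r_j):(\varepsilon,h)\in\mathcal C_j\}.$$

For $r\le r_j$, the complement of $\mathcal E$ in $(0,r)$ has measure at most $2^{1-j}r$. So $\mathcal E$ has density one at $0$. For each $s$, the corresponding solutions $u_\varepsilon$ satisfy

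$$\|u_\varepsilon-u_0\|_s\le\varepsilon^{1/2}\qquad\text{for all small }\varepsilon\in\mathcal E.\tag{21}$$

**The expansion.** By Lemma 3 with $c=0$, for almost every $h$ the pair $(0,h)$ is $\gamma$-good for some $\gamma>0$. Assume this too, and allow constants to depend on $h$.

By Proposition 5, $A_0=\partial_u\mathcal F(u_0;0,h)$ is invertible on $\mathcal Z$, with a loss of $\sigma$ derivatives. Taylor expansion in $\varepsilon$ therefore determines a unique formal solution $u_0+\sum_{n\ge1}\varepsilon^nu_n$ with $u_n\in\mathcal Z$. Its partial sums $u^{(n)}$ satisfy $\mathcal F(u^{(n)})=O(\varepsilon^{n+1})$ in every norm.

For $y=u_\varepsilon-u^{(n)}$ we have

$$A_0y=-\mathcal F(u^{(n)})-\int_0^1\big(\partial_u\mathcal F(u^{(n)}+\theta y;\varepsilon,h)-A_0\big)y\,d\theta.$$

By (9) and (21), for every $s$ and all small $\varepsilon\in\mathcal E$,

$$\|y\|_s\lesssim\varepsilon^{n+1}+\varepsilon^{1/2}\|y\|_{s+2\sigma}.$$

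Applying this $2n+2$ times gives $\|u_\varepsilon-u^{(n)}\|_s=O(\varepsilon^{n+1})$.

The substitution $(w(t),\mu,\nu,\varepsilon)\mapsto(-w(t+\pi),\mu,-\nu,-\varepsilon)$ preserves the equation and fixes $u_0$. By uniqueness, the formal series of $\mu$ is even in $\varepsilon$. Hence $\mu=\mu_0+O(\varepsilon^2)$.

Formula (2) now gives the standing waves and their expansions, and $\mathcal F_3=0$ fixes the root mean square amplitude at $\varepsilon$. Exhausting $(0,\infty)$ by countably many intervals $I$ completes the proof. ∎

## References

[AB] T. Alazard, P. Baldi, *Gravity capillary standing water waves*, Arch. Ration. Mech. Anal. 217 (2015).

[BB] M. Berti, P. Bolle, *Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential*, J. Eur. Math. Soc. 15 (2013).

[BBHM] P. Baldi, M. Berti, E. Haus, R. Montalto, *Time quasi-periodic gravity water waves in finite depth*, Invent. Math. 214 (2018).

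[BM] M. Berti, R. Montalto, *Quasi-periodic standing wave solutions of gravity-capillary water waves*, Mem. Amer. Math. Soc. 263 (2020).

[BS] P. J. Bryant, M. Stiassnie, *Water waves in a deep square basin*, J. Fluid Mech. 302 (1995).

[FMT] R. Feola, R. Montalto, S. Terracina, *Time quasi-periodic three-dimensional traveling gravity water waves*, arXiv:2509.10318.

[Gu] X. Guan, *Three-dimensional gravity-capillary standing waves: computation, resonance and instability*, arXiv:2512.11191.

[Ha] R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).

[IP1] G. Iooss, P. Plotnikov, *Small divisor problem in the theory of three-dimensional water gravity waves*, Mem. Amer. Math. Soc. 200 (2009), no. 940; arXiv:math/0601551.

[IP2] G. Iooss, P. Plotnikov, *Asymmetrical three-dimensional travelling gravity waves*, Arch. Ration. Mech. Anal. 200 (2011).

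[IPT] G. Iooss, P. Plotnikov, J. Toland, *Standing waves on an infinitely deep perfect fluid under gravity*, Arch. Ration. Mech. Anal. 177 (2005).

[La] D. Lannes, *Well-posedness of the water-waves equations*, J. Amer. Math. Soc. 18 (2005).

[Mo] R. Montalto, *Growth of Sobolev norms for time dependent periodic Schrödinger equations with sublinear dispersion*, arXiv:1802.04138.

[PT] P. Plotnikov, J. Toland, *Nash–Moser theory for standing water waves*, Arch. Ration. Mech. Anal. 159 (2001).

[RW] C. H. Rycroft, J. Wilkening, *Computation of three-dimensional standing water waves*, J. Comput. Phys. 255 (2013).

[Ta] M. E. Taylor, *Reflection of singularities of solutions to systems of differential equations*, Comm. Pure Appl. Math. 28 (1975).

[VK] G. R. Verma, J. B. Keller, *Three-dimensional standing surface waves of finite amplitude*, Phys. Fluids 5 (1962).
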